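\documentclass[11pt]{amsart}
\usepackage{amssymb,amscd}

\title{On Discrete Torsion and the Vafa--Witten Correspondence for Calabi--Yau $3$-Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}

\newtheorem*{introa}{Theorem 1: Smoothing Correspondence}
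\newtheorem*{introb}{Theorem 2: Vafa--Witten Correspondence}
\newtheorem{Theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\begin{abstract}
We prove in all genera that the Gromov--Witten theory of $T^6/(\bZ_2\times\bZ_2)$ with discrete torsion equals that of its $64$-nodal deformation with a fractional $B$-field, as predicted by Vafa--Witten and Aspinwall--Morrison--Gross. This follows from a general correspondence for smoothings of $A_1$-curves in the presence of a gerbe.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Summary of Results}

There are two ways to make a Calabi--Yau (CY) $3$-orbifold less singular, and each comes with a prediction in Gromov--Witten (GW) theory:
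\begin{enumerate}
\item a crepant resolution should share the GW theory of the orbifold, and
\item a suitable deformation should share the GW theory of the orbifold \emph{twisted by discrete torsion}.
\end{enumerate}
We are concerned with the second prediction, which originates with Vafa--Witten \cite{VW}.

Their basic example is $\cX=[E_1\times E_2\times E_3/\mu_2^2]$, where the $E_i$ are elliptic curves. Twisting by the nontrivial class $\alpha\in H^2(\mu_2^2,U(1))$ changes $(h^{1,1},h^{2,1})$ from $(51,3)$ to $(3,51)$. The resulting deformations do not smooth $\cX$. They lead to a threefold $X$ with $64$ nodes. Aspinwall--Morrison--Gross \cite{AMG} attributed the persistence of the nodes to torsion in the homology of the blow-up of $X$, and proposed that curves in $X$ be weighted by a character $B$ which detects this torsion. The expected identity is therefore
\[
\begin{CD}
GW(\cX,\alpha) @= GW(X,B).
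\end{CD}
\]

Ruan \cite{Ru} formulated a general conjecture of this type on the level of cohomology. Pan--Ruan--Yin \cite{PRY} then constructed the left side and left its relation to deformations open. The right side has been studied by mirror symmetry in the work of Schimannek and Katz--Klemm--Schimannek--Sharpe \cite{Sch,KKSS} on torsion refined invariants; see also \cite{KS}. The closest theorems we know of involve no twisting: the conifold transition formula of Li--Ruan \cite{LR}, and the toric crepant resolution theorems of Coates--Iritani--Tseng and Coates--Iritani \cite{CIT,CI}. We obtain the following results, stated precisely in Section \ref{sec:results}.

\begin{introa}
Let $\cX$ be a projective CY $3$-orbifold with a flat gerbe $\alpha$. Let $X$ be a nodal deformation which smooths a curve of $A_1$-singularities, with monodromy equal to the inner local system of $\alpha$. Then there is a flat gerbe $B$ on $X$, taking the value $-1$ at every node, such that
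\[
GW(\cX,\alpha)=GW(X,B)
\]
in every genus and nonzero degree.
\end{introa}

Two applications of Theorem \ref{thm:main} connect the Vafa--Witten orbifold to its nodal deformation.

\begin{introb}
In every genus and nonzero degree, the GW invariants of $[E_1\times E_2\times E_3/\mu_2^2]$ with discrete torsion equal the $B$-weighted GW invariants of its $64$-nodal deformation.
\end{introb}

\begin{remark}
Both theorems are identities between finite sums of invariants of projective targets. In particular, $X$ is not required to have a projective small resolution.
\end{remark}

\subsection{Outline of Proof}

We degenerate $\cX$ and $X$ into a common piece and a \emph{cap} over the singular curve $C$. The cap is a $[\bP^2/\mu_2]$-bundle for $\cX$ and a quadric bundle for $X$. Theorem \ref{thm:main} reduces to the equality of their relative invariants (Theorem \ref{thm:cap}).

To prove that equality we cut $C$ into standard pieces. The caps over these are compared using semisimplicity and Teleman's theorem \cite{Te}. We pass between absolute and relative invariants by the triangularity of Maulik--Pandharipande \cite{MP}, extended to orbifolds in \cite{CDH}. Cutting $C$ destroys odd cohomology. As in \cite{OP,ABPZ}, we deal with this through monodromy. In our case we attach extra handles, move the odd classes onto them, and then cancel the handles.

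\subsection{Plan of Paper}

Section \ref{sec:results} contains the definitions, the statements, and the deduction of Theorem \ref{thm:vw}. Section \ref{sec:local} constructs the caps and their gerbes and reduces Theorem \ref{thm:main} to Theorem \ref{thm:cap}. The latter is proved in Section \ref{sec:cap}.

\section{Main Results}\label{sec:results}

We work over $\bC$. An \emph{orbifold} is a smooth Deligne--Mumford stack with projective coarse space. A \emph{gerbe} is a flat $U(1)$-gerbe; these are classified by $H^2(-,U(1))$.

\subsection{Twisted Gromov--Witten Theory}\label{sec:twisted}

A gerbe $\alpha$ on an orbifold $V$ determines a rank one local system on the inertia stack, its \emph{inner local system}. On the sector of $g$, an element $h$ of the centralizer acts by $\alpha(g,h)/\alpha(h,g)$. Let $\cH(V)$ be the cohomology with these coefficients, graded with the age shift.

The holonomy of $\alpha$ along a twisted stable map trivializes the product of the local systems at the markings. Inserting it in the usual integrals defines the twisted invariants \cite{PRY}. Without markings the holonomy is a locally constant function, and we set
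\[
N_{g,d}(V,\alpha):=\int_{[\Mbar_g(V,d)]^{vir}}\mathrm{hol}_\alpha .
\]
Here $d$ lists the degrees against fixed rational divisor classes whose span contains an ample class.

Holonomy is locally constant in families and multiplicative under gluing. Hence the identities of virtual classes behind the CohFT axioms, deformation invariance, and the degeneration formula \cite{Li,AF} give the same formulas for twisted invariants, with diagonals expanded in $\cH$.

We use the degeneration formula in the following form. For a smooth divisor $\cD\subset V$, let $\cH_\mu(\cD)$ be the sum of the sectors on which the normal bundle has age $\mu$ mod $1$. Let $\fF(\cD)$ be the graded-symmetric algebra on $\bigoplus_{\mu>0}\cH_\mu(\cD)$. Its part $\fF_k(\cD)$ of total contact order $k$ is finite dimensional. For a monomial $\tau$ in descendant insertions, write $Z(V\,|\,\tau)$ for the series of possibly disconnected invariants with no constant components, and $Z(V/\cD\,|\,\tau)$ for its $\fF(\cD)$-valued relative version. A component of genus $g$ with $\ell$ contact points has weight $\lambda^{2g-2+\ell}$. Suppose $V$ degenerates to $V_1\cup_\cD V_2$ with smooth total space, over which the gerbe and the insertions extend. Then
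\begin{equation}\label{eq:deg}
Z(V\,|\,\tau)=\sum_{\tau=\tau_1\tau_2}\big\langle Z(V_1/\cD\,|\,\tau_1),Z(V_2/\cD\,|\,\tau_2)\big\rangle .
\end{equation}
The pairing is perfect in each contact order. Relative divisors disjoint from $\cD$ may be carried along.

\subsection{Nodal Threefolds}

Now let $V$ have dimension three, and allow it finitely many nodes (ordinary double points) with trivial isotropy. Let $V^\flat$ be the complement of the nodes and $\widetilde V$ their blow-up, with exceptional divisor $E=\bigsqcup\bP^1\times\bP^1$. The link of a node is $S^2\times S^3$. We call the first factor the \emph{sphere of the node}. In $\widetilde V$ it is homologous to the difference of the two rulings.

By a gerbe on $V$ we mean a gerbe on $V^\flat$. Since the components of $E$ are simply connected, it extends to $\widetilde V$, uniquely up to exponentials of their classes. We define the invariants of $V$ to be those of $\widetilde V$ relative to $E$ \emph{with no contact points}. They do not depend on the extension. The next lemma, which is the dimension count of \cite{LR}, identifies them with familiar invariants.

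\begin{lemma}\label{lem:nodes}
Let $V$ be a nodal projective variety, and consider connected invariants in curve classes not contracted in $V$.
\begin{enumerate}
\item The invariants of $V$ without insertions are the absolute invariants of $\widetilde V$ in classes orthogonal to every component of $E$.
\item If $\widehat V$ is a projective small resolution, its descendant invariants equal those of $V$, provided every insertion restricts to zero on the exceptional curves.
\end{enumerate}
\end{lemma}

\begin{proof}
Degenerate $\widetilde V$ or $\widehat V$ to the normal cone of the exceptional locus. The main component is $(\widetilde V,E)$, and it receives all $n$ insertions. For a contact partition $\mu$ its virtual dimension is
\[
c_1(V)\cdot\beta+n-2|\mu|+\ell(\mu),
\]
while the insertions have total degree $c_1(V)\cdot\beta+n$. So only $\mu=\emptyset$ contributes. The curve is then disjoint from $E$, and it lies in $\widetilde V$ because it is connected and not contracted.
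\end{proof}

\subsection{The Smoothing Correspondence}\label{sec:smoothing}

Let $\cX$ be a CY $3$-orbifold. An \emph{$A_1$-curve} in $\cX$ is a closed substack $\cC=C\times B\mu_2$ on whose normal bundle $\mu_2$ acts by $-1$. Here $C$ is a smooth twisted curve, possibly disconnected, with isotropy groups of order at most two. The normal bundle is $N\otimes\mathrm{sgn}$ for a rank two bundle $N$ on $C$ with $\det N=K_C$. Let $X_0$ be the stack obtained from $\cX$ by taking the coarse quotient by this $\mu_2$. It has transverse $A_1$-singularities along $C$.

\begin{definition}
A \emph{partial smoothing along $\cC$} is a flat family $X_t$ over a smooth pointed curve, with projective coarse space and central fiber $X_0$, which in \'etale coordinates near each point of $C$ is
\[
uv=w^2-t^2\qquad\text{or}\qquad uv=w^2-t^2x^2 .
\]
Here $x$ is a coordinate on $C$. We require the points of the second kind to be non-stacky, and even in number on each component of $C$.
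\end{definition}

Each point of the second kind gives a node of $X_t$. After completing the square, the tangent cone of the total space along $C$ is $\{\det A+t^2\kappa=0\}\subset \Sym^2N\oplus\cO$, where $\kappa\in H^0(K_C^2)$ has only double zeros. Thus $\kappa=s^2$ with $s\in H^0(K_C\otimes L)$ for a unique $\mu_2$-local system $L$. We call $L$ the \emph{monodromy} of the smoothing. It records how the two rulings of the quadric are permuted. If $C$ has no stacky points, the parity condition is automatic because $\deg K_C$ is even.

The inner local system of a gerbe on the sector $\cC$ is also a $\mu_2$-local system on $C$. We measure degrees with divisor classes on the total space of the family.

\begin{Theorem}\label{thm:main}
Let $X_t$ be a partial smoothing of $\cX$ along $\cC$ with monodromy $L$. Let $\alpha$ be a gerbe on $\cX$ whose inner local system on $\cC$ is $L$. For small $t\neq0$ there is a gerbe $B$ on $X_t$ which agrees with $\alpha$ outside a neighborhood of $\cC$, has holonomy $-1$ on the sphere of every node, and satisfies
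\[
N_{g,d}(\cX,\alpha)=N_{g,d}(X_t,B)
\]
for all $g\geq0$ and $d\neq0$.
\end{Theorem}

\begin{proof}
Section \ref{sec:reduction} constructs $B$ and derives the equality from Theorem \ref{thm:cap}.
\end{proof}

\subsection{The Vafa--Witten Correspondence}

Write $E_i=\{y_i^2=f_i(x_i)\}$ with $f_i$ a binary quartic. Let $G=\mu_2^2$ act by even sign changes of the $y_i$. Put $\cX=[E_1\times E_2\times E_3/G]$, and let $\alpha$ be the pullback of the nontrivial class in $H^2(G,U(1))$. The coarse space of $\cX$ is the double cover $w^2=f_1f_2f_3$ of $(\bP^1)^3$. It deforms to
\begin{equation}\label{eq:X}
X:\quad w^2=\det\begin{pmatrix}f_1&g_3&g_2\\ g_3&f_2&g_1\\ g_2&g_1&f_3\end{pmatrix},
\end{equation}
where $g_1,g_2,g_3$ are general forms of multidegrees $(0,2,2)$, $(2,0,2)$, $(2,2,0)$. Degrees $d\in\bZ^3$ are measured in $(\bP^1)^3$. The group $H_2(X^\flat,\bZ)$ is the subgroup of $H_2(\widetilde X,\bZ)$ orthogonal to the exceptional divisors. For $\beta$ in this group, let $N_{g,\beta}$ be the ordinary GW invariant of the projective manifold $\widetilde X$.

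\begin{Theorem}\label{thm:vw}
The singularities of $X$ are $64$ nodes. There is a character $B:H_2(X^\flat,\bZ)\to U(1)$, equal to $-1$ on the sphere of every node, such that
\[
N_{g,d}(\cX,\alpha)=\sum_{\deg\beta=d}B(\beta)\,N_{g,\beta}
\]
for all $g\geq0$ and $d\neq0$.
\end{Theorem}

\begin{proof}
\emph{First smoothing.} The fixed locus of $(-1,-1,1)\in G$ is an $A_1$-curve with sixteen components $[E_3/\mu_2]\times B\mu_2$. Consider the family
\[
[S_t\times E_3/\mu_2],\qquad S_t=\{y^2=f_1f_2-t^2g_3^2\},
\]
where $\mu_2$ negates $y$ and $y_3$. Since $g_3$ is nonzero where $f_1=f_2=0$, this is a partial smoothing without nodes. The reflection $y\mapsto-y$ exchanges the rulings, so the monodromy is the cover $E_3\to[E_3/\mu_2]$. This is also the inner local system of $\alpha$. Fix a small $t\neq0$ and absorb it in $g_3$. Theorem \ref{thm:main} gives a gerbe $\alpha_1$ on $\cX_1=[S\times E_3/\mu_2]$ with the same invariants as $(\cX,\alpha)$.

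The degeneration and the cap gerbes used to construct $\alpha_1$ in Section \ref{sec:reduction} are pulled back along the projection forgetting $E_3$. The isomorphism \eqref{eq:iso} used there can be chosen on $BG$, with $\rho$ trivial. So we may take $\alpha_1$ to be pulled back from $[S/\mu_2]$.

\emph{The new local system.} The stacky locus of $\cX_1$ is four copies of $C\times B\mu_2$, where
\[
C=\{\Delta=0\}\subset\bP^1\times\bP^1,\qquad \Delta=f_1f_2-g_3^2,
\]
is smooth of genus nine. By the previous paragraph, $\alpha_1$ has the same inner local system $L'$ on all four. Let $L$ be the \'etale double cover of $C$ defined by $\sqrt{f_1}$.

The curve $C$ is a smoothing of the grid $f_1f_2=0$, with sixteen vanishing circles. The function $f_1$ winds once along each circle, so $L$ has monodromy $-1$ there. So does $L'$: the circle can be moved into the region where $\alpha_1=\alpha$, and there it surrounds a point of $\cX$ with isotropy $G$. The circles cut $C$ into planar pieces, so they span a Lagrangian subspace of $H_1(C,\bZ/2)$. Hence $L'-L$ is dual to a sum of vanishing circles.

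A Dehn twist about one of the circles adds its dual class to $L'$. The nodes of the grid impose independent conditions on forms of bidegree $(4,4)$, so each such twist is realized by a loop of smooth branch curves. Transporting $\alpha_1$ around these loops does not change its invariants. We may therefore assume $L'=L$.

\emph{Second smoothing.} Replace $(g_1,g_2)$ by $(tg_1,tg_2)$ in \eqref{eq:X}. At $t=0$ we get the coarse space of $\cX_1$. Where $f_1\neq0$ the equation is
\[
w^2=\Big(f_3-\frac{t^2g_2^2}{f_1}\Big)\Delta-t^2s^2,\qquad s=\frac{f_1g_1-g_2g_3}{\sqrt{f_1}},
\]
and there is a symmetric expression where $f_2\neq0$. On $C$ we have $s=g_1\sqrt{f_1}-g_2\sqrt{f_2}$, a section of $K_C\otimes L$. As $g_1,g_2$ vary, these sections have no common zero. By Bertini's theorem $s$ has sixteen simple zeros on each of the four curves. So the family is a partial smoothing with monodromy $L$ and $64$ nodes, and Theorem \ref{thm:main} applies.

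The nodes are the points where the matrix meets the corank two locus, and it does so transversally. Hence the threefolds \eqref{eq:X} whose singularities are $64$ such nodes form a nonempty Zariski open family. Deformation invariance and Lemma \ref{lem:nodes}(1) finish the proof.
\end{proof}

An unmarked genus zero curve in $\cX$ lifts to $E_1\times E_2\times E_3$ and is therefore constant. This gives a vanishing statement on the nodal side.

\begin{corollary}
For every $d\neq0$ we have $\sum_{\deg\beta=d}B(\beta)N_{0,\beta}=0$.
\end{corollary}

\section{Local Theory}\label{sec:local}

\subsection{Notation}

The caps depend on the following data. We no longer require $\det N=K_C$.

\medskip
\begin{tabular}{c || p{9.5cm}}
$C$ & a connected smooth proper twisted curve with isotropy groups of order at most two\\
$L$ & a $\mu_2$-local system on $C$, nontrivial at every stacky point\\
$N$ & a rank two vector bundle on $C$\\
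$s$ & a section of $\det N\otimes L$\\
$\Sigma$ & the zeros of $s$, which are simple, non-stacky, and even in number
\end{tabular}
\medskip

We call the data \emph{split} if $N=M\oplus(M\otimes L)$, where $M$ is a square root of $\cO(\Sigma)$ on the coarse curve.

\subsection{The Two Caps}

Inside the bundle of lines $\bP(\Sym^2N\oplus\cO)$, with coordinates $(A,t)$, set
\[
Q=\{\det A+t^2s^2=0\},\qquad Q_0=\{\det A=0\}.
\]
We give $Q_0$ its smooth orbifold structure as a $\bP(1,1,2)$-bundle. The threefold $Q$ has one node over each point of $\Sigma$. Both contain $D=\{t=0\}=\bP(N)$, with the same normal bundle.

\begin{definition}
The \emph{caps} $\cQ$ and $\cQ_0$ are the square root stacks of $Q$ and $Q_0$ along $D$. Their common root divisor is denoted $\cD$.
\end{definition}

Thus $\cQ_0=[\bP(N\oplus\cO)/\mu_2]$. Let $a$ be the $2$-torsion line bundle on $\cQ_0$ given by the sign character.

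For split data, $Q$ is the hypersurface $uv=w^2-s^2t^2$ in $\bP(\cO\oplus\cO\oplus L\oplus\cO(-\Sigma))$. Let $H$ be the hyperplane class of this bundle and $P$ the class of a general fiber. Both are nef, $H+P$ is ample, and $D=H-|\Sigma|P$. The variables $q$ and $r$ record degrees against $H$ and $P$. The general fibers of $Q$ and $Q_0$ are $F=\bP^1\times\bP^1$ and $F_0=\bP(1,1,2)$. We denote those of $\cQ$ and $\cQ_0$ by $\cF$ and $\cF_0=[\bP^2/\mu_2]$.

\subsection{The Two Gerbes}\label{sec:gerbes}

Pass to the double cover defined by $L$, and view $s$ as a skew tensor. Away from the nodes of $Q$, the tensor $A+ts\in N\otimes N$ has rank one. Its factors are line subbundles $\Lambda_1,\Lambda_2\subset N$. They are exchanged by the deck transformation and satisfy $\Lambda_1\otimes\Lambda_2=\cO(-D)$. Therefore
\[
\Lambda_1(\cD)\oplus\Lambda_2(\cD)
\]
descends to a rank two orthogonal bundle $\cE$ on $\cQ^\flat$. On $\cQ_0$ put $\cE_0=a\oplus(a\otimes L)$. Along $\cD$ we have $\Lambda_1(\cD)=\Lambda_2(\cD)=a$, so $\cE|_\cD=\cE_0|_\cD$.

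\begin{definition}
Fix a double cover $\mathrm{Pin}(2)\to O(2)$. Let $B_0$ and $\alpha_0$ be the gerbes of $\mathrm{Pin}(2)$-structures on $\cE$ and $\cE_0$, with band enlarged from $\mu_2$ to $U(1)$.
\end{definition}

These gerbes are identified along $\cD$, and their construction works in families. Squares of classes in $H^1(-,\mu_2)$ vanish in $H^2(-,U(1))$, so the class of $\alpha_0$ is $a\cup L$. Its inner local system on the generic twisted sector of $\cD$ is $L$. The other twisted sectors of $\cD$ are points with isotropy $\mu_2^2$. There $\alpha_0$ is the nontrivial discrete torsion, so they contribute nothing. For split data we obtain
\begin{equation}\label{eq:HD}
\cH(\cD)=\big(H^*(C)\oplus H^*(C,L)\big)\otimes\langle1,H\rangle .
\end{equation}

Suppose $L$ is trivialized. Then $B_0$ is the gerbe of square roots of $\cM=\Lambda_1(\cD)$, and $\alpha_0$ is that of $a$. Both inner local systems are trivialized, compatibly along $\cD$, in such a way that the holonomy on a curve of class $\beta$ is
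\begin{equation}\label{eq:hol}
\mathrm{hol}_{B_0}=(\ii)^{\,\delta\cdot\beta},\qquad \mathrm{hol}_{\alpha_0}=1,\qquad\text{where }\delta:=2c_1(\cM).
\end{equation}
The bundle $\cM$ has degree $\pm1$ on the sphere of a node. So $B_0$ has holonomy $-1$ there, for any $L$.

For split data, the state spaces of the fibers are
\[
\cH(\cF_0)=\langle1,H,H^2,\epsilon,\theta,\theta H\rangle,\qquad
\cH(\cF)=\langle1,H,H^2,\delta,\theta,\theta H\rangle .
\]
Here $\theta$ is the unit of the twisted sector along $\cD$, and $\epsilon$ is the unit of the sector at the vertex of $F_0$. Define $\phi:\cH(\cF_0)\to\cH(\cF)$ by
\begin{equation}\label{eq:phi}
\phi(\epsilon)=-\tfrac{\ii}{2}\,\delta ,
\end{equation}
fixing the other basis elements.

Changing the trivialization of $L$ acts on each fiber by an involution $\sigma$, given by $w\mapsto-w$ together with a reflection of the orthogonal bundle. It fixes $H$ and negates $\delta$. On each twisted sector the isotropy acts on the orthogonal bundle by $-1\in SO(2)$. A reflection exchanges the two lifts of $-1$ to $\mathrm{Spin}(2)$, so $\sigma$ negates $\epsilon$, $\theta$ and $\theta H$. Consequently
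\begin{equation}\label{eq:sigma}
\phi\sigma=\sigma\phi .
\end{equation}

\subsection{Reduction to the Caps}\label{sec:reduction}

We now deduce Theorem \ref{thm:main} from the equality
\[
Z(\cQ_0/\cD)=Z(\cQ/\cD)
\]
of series twisted by $\alpha_0$ and $B_0$, which is Theorem \ref{thm:cap} below. Each component of the curve in Section \ref{sec:smoothing} gives local data as above. In particular $L$ is nontrivial at the stacky points, because $K_C$ is and $s$ does not vanish there.

Blow up $C$ in the total space of $X_t$. The central fiber becomes $\mathrm{Bl}_CX_0\cup_DQ$, and along $D$ the family has the form $xy=t$. Substitute $t^2$ for $t$, and give the resulting $A_1$-singularities along $D$ their orbifold structure. We obtain a degeneration
\[
X_t\rightsquigarrow\cX^\circ\cup_\cD\cQ,\qquad \cX^\circ=\mathrm{Bl}_\cC\cX .
\]
Its total space is smooth once the curves of nodes are blown up. The same construction for the constant family is the deformation to the normal cone
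\[
\cX\rightsquigarrow\cX^\circ\cup_\cD\cQ_0 .
\]

Pull $\alpha$ back to the second family. Its restriction to $\cQ_0$ comes from $\cC$. For connected $C$, the K\"unneth formula gives
\[
H^2(\cC,U(1))=H^2(C,U(1))\oplus\big(a\cup H^1(C,\mu_2)\big),
\]
and the second component is the inner local system. By hypothesis we may therefore choose an isomorphism
\begin{equation}\label{eq:iso}
\alpha|_{\cQ_0}\cong\alpha_0\otimes\rho
\end{equation}
with $\rho$ pulled back from $C$. Since $H^2(C,U(1))=U(1)$, the gerbe $\rho$ only rescales the variable recording the degree over $C$.

Use \eqref{eq:iso} along $\cD$ to glue $\alpha|_{\cX^\circ}$ to $B_0\otimes\rho$. This gives a gerbe on the central fiber of the first family. The family is proper, so the gerbe extends over a small disc. Let $B$ be its restriction to $X_t$. It agrees with $\alpha$ away from $\cC$ and is $-1$ on the sphere of each node.

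Apply \eqref{eq:deg} to both families. The contributions of $\cX^\circ$ are identical, and those of the caps agree by Theorem \ref{thm:cap}. Taking logarithms proves Theorem \ref{thm:main}.

\section{The Cap Correspondence}\label{sec:cap}

It remains to prove the following local statement.

\begin{Theorem}\label{thm:cap}
For all data $(C,L,N,s)$ as in Section \ref{sec:local}, and in each degree over $C$, the series twisted by $\alpha_0$ and $B_0$ satisfy
\[
Z(\cQ_0/\cD)=Z(\cQ/\cD).
\]
\end{Theorem}

The argument has four steps.
\begin{itemize}
\item We replace relative invariants by absolute descendant invariants.
\item We compare three standard pairs of caps.
\item We cut $C$ into standard pieces, which handles all insertions that survive the cutting.
\item We recover the remaining odd insertions from monodromy.
\end{itemize}

We may assume the data are split. Indeed, $N$ and $M\oplus(M\otimes L)$ have the same determinant and isotropy representations. A sufficiently negative line bundle from the coarse curve is a subbundle of both, so they deform to the same direct sum. The choice of $M$ is also immaterial. Twisting it by a $2$-torsion bundle leaves the caps unchanged and multiplies $\alpha_0$ and $B_0$ by the same gerbe from $C$.

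\subsection{Relative and Absolute Invariants}

The next two lemmas are the form of \cite{MP,CDH} that we need. We include proofs to account for the gerbe.

\begin{lemma}\label{lem:span}
Let $Y=\bP(\cN\oplus\cO)$ be a $\bP^1$-bundle over an orbifold $\cD$, with a gerbe pulled back from $\cD$. Let $\tau$ run over monomials in descendants of classes pushed forward from the zero section. The fiber class parts of $Z(Y/\cD_\infty\,|\,\tau)$ span each $\fF_k(\cD_\infty)$ over $\bC((\lambda))$.
\end{lemma}

\begin{proof}
First consider connected genus zero maps with one insertion $\gamma\psi^j$ and one contact point, of order $\mu$. The class $\gamma$ must lie on a sector where $\cN$ has age $\mu$ mod $1$. The maps with marking on the zero section have relative virtual dimension $\lceil\mu\rceil-1$ over that sector. So the term of contact order $\mu$ vanishes for $j<\lceil\mu\rceil-1$, and it is $c\gamma$ for $j=\lceil\mu\rceil-1$, where $c$ is an integral on one fiber.

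To see that $c\neq0$, localize on the fiber, with tangent weight $\nu$ at zero. In a fixed map, the part in the expansion at infinity is connected, since there is only one contact point. As the genus is zero, each vertex over zero is the end of a single cover of the fiber. If the marked cover has degree $\mu'$, then $\mu'\equiv\mu$ mod $1$ and $\psi=-\nu/\mu'$. The equivariant lift
\[
\prod_{0<\mu'<\mu,\ \mu'\equiv\mu}(\psi+\nu/\mu')
\]
of $\psi^{\lceil\mu\rceil-1}$ therefore vanishes on every fixed locus except the single cover of degree $\mu$. That fixed point is isolated and unobstructed, so $c\neq0$. We have obtained a triangular isomorphism $J$ from single insertions to $\bigoplus_\mu\cH_\mu(\cD_\infty)$.

Now work in the algebra $\fF(\cD_\infty)$ modulo contact order greater than $k$, keep only fiber classes, and multiply each insertion by $\lambda$. The series $Z(Y/\cD_\infty)$ is a unit. The quotient $Z(Y/\cD_\infty\,|\,\tau)/Z(Y/\cD_\infty)$ is a sum, over set partitions of the insertions, of products of connected series. A connected term with $n\geq1$ insertions has weight $\lambda^{2g-2+\ell+n}$. The exponent is positive unless $(g,\ell,n)=(0,1,1)$. So modulo $\lambda$ the quotient is $\Sym(J)(\tau)$, and these elements span.
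\end{proof}

\begin{lemma}\label{lem:rel}
Let $(V,\cD)$ and $(V',\cD)$ have the same normal bundle and the same gerbe along $\cD$. Record degrees by corresponding divisor classes which agree on $\cD$, and whose span contains $[\cD]$ and an ample class. Let $\mathcal A$ be a set of pairs of classes on $V$ and $V'$ with equal restrictions to $\cD$. Suppose the absolute descendant invariants with insertions from $\mathcal A$ and pushforwards from $\cH(\cD)$ agree. Then the relative descendant invariants with insertions from $\mathcal A$ agree.
\end{lemma}

\begin{proof}
Degenerate both targets to the normal cone of $\cD$, moving the pushforward insertions to the zero section of the common bubble $Y$. Induct on the number of insertions from $\mathcal A$, and then on the ample degree. In the difference of the two formulas \eqref{eq:deg}, all terms cancel except those where $Y$ carries a fiber class and no insertion from $\mathcal A$. So the difference of the relative invariants is orthogonal to the vectors of Lemma \ref{lem:span}, and it vanishes.
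\end{proof}

Call an insertion on a cap \emph{admissible} if it is a descendant of a class pushed forward from $\cH(\cD)$, or from the state space of a general fiber over which $L$ is trivialized. Identify admissible insertions on $\cQ_0$ and $\cQ$ by the identity on $\cH(\cD)$ and by $\phi$ on fibers. We say that the caps \emph{match} if all their absolute invariants of nonzero degree with admissible insertions agree. By Lemma \ref{lem:rel}, Theorem \ref{thm:cap} will follow once we know that the caps always match.

When $L$ is trivial we can dispense with the root construction.

\begin{lemma}\label{lem:root}
Let $L$ be trivial, and weight the invariants of $Q$ by \eqref{eq:hol}. Suppose the descendant invariants of $Q_0$ and $Q$ in nonzero degree agree under $\phi$ for insertions pushed forward from $D$ and from general fibers. Then the caps match.
\end{lemma}

\begin{proof}
Both $\epsilon$ and $\delta$ restrict to zero on $D$. By Lemma \ref{lem:rel}, the invariants relative to $D$ with fiber insertions agree. Degenerate to the normal cone of $D$, and take the square root along the strict transform of $D\times\mathbb A^1$. This degenerates $\cQ_0$ and $\cQ$ to $Q_0\cup_DY'$ and $Q\cup_DY'$ with the same $Y'$. The insertions from $\cD$ go to $Y'$. Now apply \eqref{eq:deg}.
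\end{proof}

\subsection{Semisimple Reconstruction}\label{sec:recon}

We use two standard results. Write $*$ for the small quantum product of a target $V$, and set
\[
\bL(z)\gamma=\gamma+\sum_{\beta\neq0}\sum_b\Big\langle\gamma,\frac{e_b}{z-\psi}\Big\rangle_{0,\beta}e^b ,
\]
where $e_b,e^b$ are dual bases and the Novikov monomials are suppressed.

\begin{enumerate}
\item[(R1)] Suppose $\cH(V)$ has only even classes and $\xi=c_1(V)*$ has simple spectrum. By Teleman's theorem \cite{Te}, the GW classes in $H^*(\Mbar_{g,n})$ are given by Givental's graph sum. The idempotents are the spectral projections of $1$. The $R$-matrix is found recursively from $\xi$ and the grading, dividing only by integers and by differences of eigenvalues. So, for a fixed graded space with pairing and unit, the GW classes are universal rational functions of the matrix $\xi$. These functions are regular at every self-adjoint matrix with simple spectrum for which $1$ is cyclic.
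\item[(R2)] For $2g-2+n>0$, descendant invariants are obtained from the GW classes by replacing $\gamma\psi^j$ with the polynomial part of $\bar\psi^j\,\bL^*(\bar\psi)\gamma$, where $\bar\psi$ is the cotangent class on $\Mbar_{g,n}$ \cite{KM,Ts}. The divisor equation reduces the other invariants of nonzero degree to these.
\end{enumerate}

In our examples the divisor equation also gives
\begin{equation}\label{eq:qde}
(H+zq\partial_q)\bL=\bL\circ(H*),\qquad (P+zr\partial_r)\bL=\bL\circ(P*).
\end{equation}
Write $\bL=U\bL'$ with $U=\bL|_{q=r=0}$. Then $U$ commutes with $H$ and $P$, and $\bL'$ is the unique solution of \eqref{eq:qde} with constant term $1$. In particular $\bL'$ and the pair $(H*,P*)$ determine each other. If $H+P$ is ample, then $U=1$.

\subsection{Three Standard Caps}

Let $Y\subset\bP^4$ be the quadric cone $uv=w^2-\zeta^2$, with fifth coordinate $\zeta'$. Let $\widehat Y$ be a small resolution, $\Gamma$ the class of the pencil of planes that it resolves, and $\delta=2\Gamma-H$. Let $Y_0=\bP(1,1,2,2)$, with coarse space $uv=w^2$. The hyperplane sections $\zeta'=0$ of $\widehat Y$ and $Y_0$ are $F$ and $F_0$. We weight a curve class by $q^{H\cdot\beta}y^{\delta\cdot\beta}$, so that \eqref{eq:hol} is the specialization $y=\ii$. The surface case of the next lemma is a version of the comparison of $\bP(1,1,2)$ with $\mathbb F_2$ in \cite{CIT}.

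\begin{lemma}\label{lem:small}
For each of the pairs $(F_0,F)$ and $(Y_0,\widehat Y)$, the operator $H*$ on the second member has entries in $\bC[q,y^{\pm1}]$. The $\bC[H]$-linear map $\phi$ given by $\phi(1)=1$ and \eqref{eq:phi} is a graded isometry, and it intertwines the two operators $H*$ at $y=\ii$.
\end{lemma}

\begin{proof}
Let $n\in\{2,3\}$ be the dimension. The cohomology has a basis consisting of the $H^j$ with $j\leq n$, and the $H^j\epsilon$ or $H^j\delta$ with $j\leq n-2$. The two groups are orthogonal, and
\[
\textstyle\int H^n=2,\qquad(\epsilon,H^{n-2}\epsilon)=\frac12,\qquad(\delta,H^{n-2}\delta)=-2 .
\]
So $\phi$ is an isometry. On the weighted projective spaces, by \cite{CCLT}, the only quantum corrections to $H*$ are
\[
H*H^{n-2}\epsilon=q,\qquad H*H^n=4q\epsilon .
\]

On the quadrics $c_1=nH$, so only classes with $H\cdot\beta=1$ contribute. Only the two classes of lines occur; for $\widehat Y$ this follows from Lemma \ref{lem:nodes}(2). They have $\delta\cdot\beta=\pm1$. The lines of either class through a general point sweep out a linear space, of class $(H\mp\delta)/2$. Therefore
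\begin{align*}
H*H^{n-1}&=H^n+q(y+y^{-1}),\\
H*H^{n-2}\delta&=q(y-y^{-1}),\\
H*H^n&=q(y+y^{-1})H-q(y-y^{-1})\delta ,
\end{align*}
and the other products are classical. Setting $y=\ii$ gives the claim.
\end{proof}

\begin{proposition}[Products]\label{prop:product}
If $L$ is trivial and $\Sigma=\emptyset$, the caps match.
\end{proposition}

\begin{proof}
Here $Q_0=C\times F_0$ and $Q=C\times F$. On $F_0$ we have $c_1=2H$, and the characteristic polynomial of $H*$ is $x^4-4q^2$. By Lemma \ref{lem:small} and (R1), $\phi$ identifies the GW classes of $F_0$ with the weighted GW classes of $F$. By the product formula \cite{AJT}, the same holds after multiplying by $C$. By (R2) all descendant invariants agree. Apply Lemma \ref{lem:root}.
\end{proof}

\begin{proposition}[Two nodes]\label{prop:nodes}
If $C=\bP^1$ and $|\Sigma|=2$, the caps match.
\end{proposition}

\begin{proof}
Choose $s'\in H^0(\cO(2))$ with no zero in common with $s$. Setting $(\zeta,\zeta')=(st,s't)$ identifies $Q$ and $Q_0$ with the hypersurfaces $s'\zeta=s\zeta'$ in $\bP^1\times Y$ and $\bP^1\times Y_0$. They have class $H+2P$. The preimage $\widehat Q\subset\bP^1\times\widehat Y$ is a projective small resolution of $Q$. We choose $\widehat Y$ so that $\Lambda_2$ extends over $\widehat Q$. Then the two definitions of $\delta$ agree on $Q^\flat$.

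The threefold $\widehat Q$ is a $\bP^1$-bundle over $\bP^1\times\bP^1$, and $Q_0$ is a toric $\bP(1,1,2)$-bundle over $\bP^1$. In both cases the restriction $\iota^*$ from the ambient cohomology is surjective. By duality its kernel is the annihilator of $H+2P$. So $\phi$ induces a graded isometry $\cH(Q_0)\to\cH(\widehat Q)$.

\emph{Genus zero.} Let $\bL_{d,k}$ be the coefficient of $q^dr^k$ in the operator $\bL$ of the ambient space, and put
\[
\bM=\sum_{d,k}q^dr^k\prod_{j=1}^{d+2k}(H+2P+jz)\,\bL_{d,k}.
\]
This is homogeneous, with $\deg q=2$ and $\deg r=\deg y=0$. Also $U(1)=1+O(z^{-2})$. Hence
\[
\bM(1)=\sum_kr^k\frac{\prod_{j=1}^{2k}(H+2P+jz)}{\prod_{j=1}^k(P+jz)^2}+O(z^{-2})=f\cdot\Big(1+\frac{\eta}{z}\Big)+O(z^{-2}),
\]
where $f$ and $\eta=\eta_HH+\eta_PP$ are series in $r$, the same for both targets.

The line bundle of class $H+2P$ is globally generated and comes from the coarse space, so the quantum Lefschetz theorem applies \cite{CG,Ts}. It says that every $\iota^*\bM(\gamma)$ is obtained by applying
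\[
e^{\eta/z}\,\bL_{\rm hyp}(qe^{\eta_H},re^{\eta_P})
\]
to a vector polynomial in $z$, where $\bL_{\rm hyp}$ belongs to the hypersurface. Thus this operator is the factor $1+O(z^{-1})$ in the Birkhoff factorization of $\iota^*\bM$, restricted to a complement of $\ker\iota^*$.

We have $\bM=U\bM'$, where $\bM'$ is built from $\bL'$ in the same way. The operator $U=1+O(z^{-1})$ descends through $\iota^*$. By uniqueness of the factorization, $\bL'_{\rm hyp}$ is computed from $\bM'$ alone. This computation is polynomial in the coefficients of $\bM'$. By Lemma \ref{lem:small}, the operators $\bL'_{\rm hyp}$, $H*$ and $P*$ of $\widehat Q$ therefore have entries in $\bC[y^{\pm1}][[q,r]]$. At $y=\ii$ they correspond under $\phi$ to those of $Q_0$.

\emph{Higher genus.} The toric orbifold $Q_0$ has nef first Chern class $2H$. By toric mirror symmetry \cite{Ir,CCIT}, the eigenvalues of $c_1*$ are, up to the mirror map, the critical values of
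\[
(x_1+x_1^{-1})\,q/x_2+x_2+x_3+rx_2^2/x_3 .
\]
These are the eight distinct quantities $\pm2\sqrt{\pm2q(1\pm2\sqrt r)}$, and $\cH(Q_0)$ has dimension eight. So (R1) applies to $Q_0$. It applies to $\widehat Q$ as well, and the rational functions there are regular at the specialization $y=\ii$.

Take insertions in the ideal generated by $H$ and $P$. This ideal contains all pushforwards from $D$ and from fibers. Its elements restrict to zero on the exceptional curves, so $U^*$ fixes them and (R2) involves only $\bL'_{\rm hyp}$. By Lemma \ref{lem:nodes}(2), the coefficient of $q^dr^k$ in such an invariant of $\widehat Q$ is an invariant of $Q$ when $(d,k)\neq0$. In particular it is a Laurent polynomial in $y$. We may now clear denominators in the reconstruction formula and set $y=\ii$. The result is the formula for $Q_0$. Lemma \ref{lem:root} completes the proof.
\end{proof}

\begin{proposition}[Two stacky points]\label{prop:football}
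If $C=[\bP^1/\mu_2]$ and $\Sigma=\emptyset$, the caps match.
\end{proposition}

\begin{proof}
The caps are $[\bP^1\times\cF_0/\mu_2]$ and $[\bP^1\times\cF/\mu_2]$, where $\mu_2$ acts on the fiber by $\sigma$. We claim that no twisted sector contributes to their state spaces.

The first cap is $[\bP^1\times\bP^2/\mu_2^2]$ with its nontrivial discrete torsion. The group acts trivially on the cohomology of each fixed locus, and by a nontrivial character on its local system. This proves the claim for $\cQ_0$. The twisted sectors of $\cQ$ are $\cD$, isolated points of $\cD$, and the curves $w=0$ in the two stacky fibers. The first two kinds contribute nothing, for the same reason. Each of the curves rigidifies to $[\bP^1/\mu_2]$. Its two stacky points lie on $\cD$, so its local system is nontrivial there. Its cohomology is thus the anti-invariant part of $H^*(\bP^1)$, which is zero.

Both state spaces are therefore $\bC[H,P]/(H^3,P^2)$, with the same pairing and first Chern class. Corresponding admissible insertions give the same element of this ring, since the classes negated by $\sigma$ push forward to zero.

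A genus zero curve without stacky markings has no stacky nodes, so it lifts to the double cover $\bP^1\times\cF_0$ or $\bP^1\times\cF$. Hence the genus zero invariants of the caps are half those of these products. Every monomial in $H,P$ of positive degree is admissible. By Proposition \ref{prop:product} the two small quantum rings agree. Up to rescaling the generators they are the quantum ring of $\bP^1\times\bP^2$, where $c_1*$ has simple spectrum. Now apply (R1) and (R2).
\end{proof}

\subsection{Cutting the Base Curve}

Fix the degree $k$ over $C$. Call an admissible insertion \emph{horizontal} if it comes from the part $H^0(C)\oplus H^0(C,L)$ of \eqref{eq:HD}. All other admissible insertions restrict to zero on a general fiber. From now on, every series includes the exponential of a finite linear combination of horizontal insertions, with formal coefficients $\bt$. In a degeneration, this exponential appears on every component. We work over the local domain $R=\bC((\lambda))[[q,\bt]]$.

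For a monomial $\tau$ of fiber insertions, let
\[
v(\tau)\in\fF_k(\cF)\otimes R
\]
be the series of $\bP^1\times\cF$ relative to one fiber. Define $v_0(\tau)$ likewise for $\cF_0$.

\begin{lemma}\label{lem:Phi}
There is a unique isometry $\Phi:\fF_k(\cF_0)\otimes R\to\fF_k(\cF)\otimes R$ with $\Phi v_0(\tau)=v(\phi\tau)$. If $L$ is nontrivial, $\Phi$ commutes with $\sigma$. If the caps over a curve $C'$ match, then $\Phi$ identifies their series relative to any collection of general fibers, with any admissible insertions.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:span} and Nakayama's lemma, the $v_0(\tau)$ and the $v(\tau)$ span their modules. By \eqref{eq:deg}, their pairings are absolute invariants of $\bP^1\times\cF_0$ and $\bP^1\times\cF$. These agree by Proposition \ref{prop:product}. Since both pairings are perfect, $\Phi$ exists and is unique.

If $L$ is nontrivial, then $H^0(C,L)=0$ and the horizontal insertions are $\sigma$-invariant. So $\sigma v(\tau)=v(\sigma\tau)$, and similarly for $v_0$. Now \eqref{eq:sigma} gives $\Phi\sigma=\sigma\Phi$.

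Finally, pair a relative series over $C'$ with a vector $v(\tau_j)$ at each relative fiber. By \eqref{eq:deg}, the result is an absolute series over $C'$ with the extra insertions $\tau_j$. The absolute series agree and these vectors span, which proves the last claim.
\end{proof}

Call an insertion \emph{odd} if it comes from the part $H^1(C)\oplus H^1(C,L)$ of \eqref{eq:HD}.

\begin{proposition}\label{prop:cut}
Let $T\subset C$ be a subsurface with one boundary circle, containing no stacky points or points of $\Sigma$, on which $L$ is trivial. The invariants of the two caps agree for admissible insertions whose odd classes are supported in $T$.
\end{proposition}

\begin{proof}
The number of stacky points is even, because $L$ has monodromy $-1$ around each. Choose disjoint discs outside $T$ which enclose the stacky points in pairs and the points of $\Sigma$ in pairs. Then $L$ is trivial on their boundaries. In the remaining surface, choose disjoint nonseparating circles on which $L$ is trivial and whose complement is connected and planar. This is possible because the kernel of a linear form on a symplectic vector space over $\bZ/2$ contains a Lagrangian subspace.

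Contract the boundaries of $T$ and of the discs, and two parallel copies of each nonseparating circle. After deforming the pointed curve, this is realized by an algebraic degeneration. Its central fiber has one central $\bP^1$ and the following pairwise disjoint components:
\begin{itemize}
\item a curve obtained by closing up $T$;
\item copies of $\bP^1$ containing two points of $\Sigma$;
\item copies of $[\bP^1/\mu_2]$;
\item copies of $\bP^1$ meeting the central component twice.
\end{itemize}
The local system $L$ extends over the family. Since $\Sigma$ has even degree on each component, a square root $M$ exists on the family near the central fiber. So the caps and their gerbes extend. The given insertions extend too.

Over each component the caps match, by Propositions \ref{prop:product}, \ref{prop:nodes} and \ref{prop:football}. At each node the fibers are glued by $1$ or $\sigma$, in the same way for both caps. If $L$ is trivial, we can use $1$ at every node. By Lemma \ref{lem:Phi}, the two degeneration formulas agree.
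\end{proof}

\subsection{Odd Classes}

Let $\mathsf G_0$ be the operator on $\fF_k(\cF_0)\otimes R$ defined by the product of $\cF_0$ with an elliptic curve, relative to two fibers. Define $\mathsf G$ in the same way for $\cF$. By Proposition \ref{prop:product} and Lemma \ref{lem:Phi}, $\Phi\mathsf G_0=\mathsf G\Phi$.

\begin{lemma}\label{lem:handle}
The operator $\mathsf G$ is injective.
\end{lemma}

\begin{proof}
It suffices to show that $\det\mathsf G_0\neq0$ at $\bt=0$.

The small quantum ring of $\cF_0=[\bP^2/\mu_2]$ is graded by $\mu_2$. Its untwisted part is $\bC[h]/(h^3-q^2)$ with $h=H/2$. For degree reasons $\theta*\theta=h$, so $\theta$ is invertible over $\bC((q))$. The ring is therefore $\bC[\theta]/(\theta^6-q^2)$. Over an algebraic closure it is semisimple. Let $\Delta_1,\dots,\Delta_6$ be the inverse norms of its idempotents. The degree zero part of the genus $g$ GW class of $\cF_0$ is $\sum_j\Delta_j^{g-1}$.

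Let $T_m$ be a curve of genus $m+1$, with $m\geq1$. Degenerating it to a ring of $m$ elliptic curves shows that $\mathrm{tr}\,\mathsf G_0^m$ is the degree $k$ part of $Z(T_m\times\cF_0)$. Components of degree zero over $T_m$ have positive virtual dimension and do not contribute. A connected curve of genus $g$ and degree $e>0$ over $T_m$ has $g-1\geq em$, with equality only for \'etale covers. The product formula and the Frobenius formula for \'etale covers now give
\[
\mathrm{tr}\,(\lambda^{-2k}\mathsf G_0)^m=\sum_{\pi}c_\pi^m+O(\lambda),\qquad
c_\pi=\prod_{j=1}^6\Delta_j^{|\pi_j|}\Big(\frac{|\pi_j|!}{\dim\pi_j}\Big)^2 .
\]
The sum is over $6$-tuples of partitions of total size $k$. The number of such tuples is $\dim\fF_k(\cF_0)$. By Newton's identities,
\[
\det(\lambda^{-2k}\mathsf G_0)=\prod_\pi c_\pi+O(\lambda)\neq0 .\qedhere
\]
\end{proof}

\subsection{End of the Proof}

Let $\tau$ be any monomial of admissible insertions over $C$ which are not horizontal. Let $w_0$ and $w$ be the corresponding series of $\cQ_0$ and $\cQ$ relative to one general fiber. Attach a chain of $m$ elliptic curves at that fiber, with $L$ trivial on the chain, and smooth the result to a curve $C'$. The new handles form a subsurface $T\subset C'$ of genus $m$. For any monomial $\tau'$ of fiber insertions, \eqref{eq:deg} identifies
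\begin{equation}\label{eq:last}
\langle v_0(\tau'),\mathsf G_0^mw_0\rangle\qquad\text{and}\qquad\langle v(\phi\tau'),\mathsf G^mw\rangle
\end{equation}
with the absolute series of the two caps over $C'$, with insertions $\tau\tau'$.

Regard these absolute series as multilinear forms in their odd arguments. The caps and their gerbes vary in families over a finite cover of the moduli space of pointed curves. So both forms are invariant under a finite index subgroup of the mapping class group.

Suppose $L$ is nontrivial and $C'$ has genus at least four. By \cite[Theorem 1.3]{LLS}, which extends \cite{Lo}, the Zariski closure of the image of such a subgroup in the automorphisms of the first cohomology of the double cover contains
\[
\Sp\big(H^1(C')\big)\times\Sp\big(H^1(C',L)\big).
\]
If $L$ is trivial, the two spaces coincide and the closure contains the diagonal symplectic group. In either case, for large $m$, Witt's theorem gives an element of this group which carries both $H^1(C)$ and $H^1(C,L)$ into the classes supported in $T$.

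By Proposition \ref{prop:cut}, the two quantities \eqref{eq:last} are therefore equal. The $v(\phi\tau')$ span, so $\mathsf G^m(\Phi w_0-w)=0$. Lemma \ref{lem:handle} gives $\Phi w_0=w$. Pairing with $v(\emptyset)=\Phi v_0(\emptyset)$ shows that the caps over $C$ match. By Lemma \ref{lem:rel}, this proves Theorem \ref{thm:cap}. \qed

\end{document}
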